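\documentclass{amsart}
\usepackage{amssymb, enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\fG{\mathfrak{G}}
\newcommand\fT{\mathfrak{T}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\gm{\mathbb{G}_{\mathrm m}}
\newcommand\sm{^{\mathrm{sm}}}
\newcommand\gp{^{\mathrm{gp}}}
\newcommand\ov{\overline}
\DeclareMathOperator\val{val}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\spec{Spec}
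\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\LogPic{LogPic}
\DeclareMathOperator\LogU{LogU}
\DeclareMathOperator\GL{GL}

\begin{document}

\title{Logarithmic moduli of semistable vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the logarithmic Picard group of a semistable curve over a discrete valuation ring to vector bundles of any rank. The definition involves no polarization, and in residue characteristic zero it is compatible with tensor products. We prove that the resulting moduli problem is represented, up to logarithmic alteration, by a log smooth stack of finite type, which is proper when rank and degree are coprime. The main step is a semistable reduction theorem in which the limit is a semistable parabolic bundle on every component of the special fiber.
\end{abstract}

\maketitle

\section{Introduction}

Degenerations of the moduli space $U(r,d)$ of semistable bundles on a curve have been built from torsion-free sheaves (\cite{seshadri}, \cite{pandharipande}), and from bundles on curves with chains of rational components. The second method is due to Gieseker (\cite{gieseker}). It was developed by Nagaraj--Seshadri, Schmitt and Kausz (\cite{NS}, \cite{schmitt}, \cite{kausz}), and combined with orbifold nodes by Solis (\cite{solis}). When the special fiber is reducible, these constructions need a polarization in order to give a proper space. Also, neither class of objects is closed under tensor product.

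In rank one, logarithmic geometry removes both defects. The logarithmic Picard group $\LogPic$, studied by Kajiwara and Olsson (\cite{kajiwara}, \cite{olsson}) and constructed for all logarithmic curves by Molcho and Wise (\cite{MW}), is proper, log smooth, free of choices, and a group. It is not a scheme, but it has logarithmic modifications that are. This raises two questions in higher rank.

\begin{enumerate}[\upshape (1)]
\item Is there a proper log smooth degeneration of $U(r,d)$ that needs no polarization and equals $\LogPic$ when $r=1$?
\item Can tensor product be extended to it?
\end{enumerate}

Foundations for sheaves of higher rank in logarithmic geometry have recently been proposed in \cite{BCW} and \cite{DHKMS}, but to our knowledge no such moduli space has been constructed. We answer both questions for one-parameter degenerations.

Let $C$ be a semistable curve over a discrete valuation ring $R$. A vector bundle on the smooth locus of $C$ induces a parabolic bundle, with rational weights at the nodes, on each component of the special fiber. We call it \emph{semistable} if all these parabolic bundles are semistable. No slopes on different components are compared, which is why no polarization appears. The condition is very restrictive; nevertheless we show that every semistable bundle on the generic fiber has such an extension after a finite base change (Theorem~\ref{thm:existence}). The extension is unique up to vertical twists when $r$ and $d$ are coprime.

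In families, the weights become ratios of sections of the logarithmic structure, and we obtain a stack $\LogU(r,d)$ on log regular $R$-schemes. Our main result (Theorem~\ref{thm:main}) says that $\LogU(r,d)$ agrees, up to logarithmic alteration, with a log smooth algebraic stack of finite type over $R$. This stack is proper if $r$ and $d$ are coprime. In residue characteristic zero the stacks $\LogU(r,d)$ are closed under tensor product. For $r=1$ we recover $\LogPic$ (Example~\ref{ex:rank-one}).

Several of the ideas have a history. That unitary bundles converge to parabolic bundles when a Riemann surface is pinched is familiar in gauge theory (see \cite{daskalopoulos-wentworth}). Semistability on every component of a model is part of the condition that Deninger and Werner impose as a hypothesis in \cite{deninger-werner}. Our existence proof uses Langton's elementary modifications (\cite{langton}). Because the base change is not bounded in advance, we replace his termination argument by the maximization of a function on the set of all models, in the manner of Donaldson's functional (\cite{donaldson}) and of Burnol's non-archimedean Kempf--Ness theorem (\cite{burnol}). The parameter stack is obtained from Faltings' local model (\cite{faltings-moduli}) by means of complete collineations, as in \cite{kausz}.

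We do not construct a stack of finite type over $\ov{\cM}_g$. The inequalities that define semistability involve the reciprocals of the thicknesses of the nodes, so they stop being linear when these thicknesses vary independently.

\subsection*{Description of contents}
Section~\ref{sec:prelim} fixes the notation and collects some standard facts. In Section~\ref{sec:models} we attach parabolic bundles to a model and prove uniqueness of semistable models; existence is the subject of Section~\ref{sec:reduction}. Section~\ref{sec:log} defines logarithmic vector bundles and constructs a parameter stack for them. The main theorem is proved in Section~\ref{sec:main}.

\section{Notation and preliminary results}\label{sec:prelim}

\subsection{Conventions}
We fix a complete discrete valuation ring $R$, with uniformizer $\pi$, fraction field $K$ and algebraically closed residue field $k$. The valuation on $\ov K$ is normalized by $\val\pi=1$. We write $K'$ for a finite extension of $K$, $R'$ for its ring of integers, $\varpi$ for a uniformizer of $R'$, and $\epsilon=\val\varpi$. Lengths of $R'$-modules are multiplied by $\epsilon$, so that they are invariant under base change. A \emph{trait} in an $R$-scheme $T$ is an $R$-morphism $\spec R'\to T$. Its \emph{center} is the image of the closed point. If $T$ is flat and of finite type, every point of $T(k)$ is the center of a trait.

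We fix a flat projective curve $C$ over $R$. We assume that $C_K$ is smooth and geometrically connected of genus $g\ge2$, and that $C_k$ is nodal with smooth components $C_v$, $v\in V$. Every such $C_K$ has a model of this kind after a finite extension. Let $C^v\subseteq C$ be the complement of the components other than $C_v$. The smooth locus is $j\colon C\sm=\bigcup_vC^v\hookrightarrow C$.

At a node $e$ joining $C_v$ and $C_w$ we choose an \'etale local equation $xy=t_e$, with $t_e\in R$ and $x$ a coordinate on $C_v$. Set $\ell_e=\val t_e$. Let $m_v$ be the number of nodes on $C_v$, and $\kappa_v=g(C_v)-1+m_v/2$, so that $\sum\kappa_v=g-1$. The Laplacian $\Delta\colon\QQ^V\to\QQ^V$ is
\[
(\Delta f)_v=\sum_{e\text{ joining $v$ to $w$}}\frac{f_w-f_v}{\ell_e}.
\]
Its kernel consists of the constants, and its image of the vectors with sum zero.

\subsection{Parabolic bundles}
It is convenient to describe parabolic bundles (\cite{MS}) by order functions. A \emph{parabolic bundle} on a smooth projective $k$-curve $X$ is a finite-dimensional $k(X)$-vector space $W$ with, for each $p\in X(k)$, a function on the completion of $W$ at $p$ that has the form
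\[
\ord_p\Bigl(\sum c_is_i\Bigr)=\min_i(\ord_pc_i+\alpha_i),\qquad\alpha_i\in\QQ,
\]
in some basis $(s_i)$. We require that one basis of $W$, with all $\alpha_i=0$, serve for almost all $p$. The $\alpha_i$ modulo $\ZZ$ are the \emph{weights} at $p$. The multiplicity of the weight $\alpha$ is the dimension of $\gr_p^\alpha W=\{\ord_p\ge\alpha\}/\{\ord_p>\alpha\}$.

Subspaces, quotients, duals and tensor constructions inherit order functions. The \emph{degree} of $W$ is $\sum_p\ord_p s$, for any generator $s$ of $\det W$; it is additive in exact sequences. The slope $\mu$ and semistability are defined as usual. Two order functions have a common basis of the above kind. Hence a linear bijection that raises $\ord_p$ by at least $\theta_p$ for every $p$ raises the slope by at least $\sum\theta_p$, with equality only if it raises every $\ord_p$ by exactly $\theta_p$.

Semistability is open in families with fixed weights (\cite{MS}). In characteristic zero it is preserved by tensor products, as one sees on a Galois cover of $X$ where the weights become integral.

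\subsection{Toroidal schemes}
We call \emph{toroidal} a flat $R$-scheme $T$ of finite type that is log regular, in the sense of \cite{kato}, for the logarithmic structure $M$ of functions invertible on $T_K$. Such a scheme is normal, and every $R$-morphism between toroidal schemes is logarithmic. An algebraic stack is toroidal if it has a smooth cover by toroidal schemes. Log smoothness over $R$ always refers to these logarithmic structures.

For $z\in T(k)$, let $P_z$ be the polytope of homomorphisms $\nu\colon\ov M_z\to\RR_{\ge0}$ with $\nu(\pi)=1$. We identify $\ov M_z\gp\otimes\QQ$ with the space of rational affine functions on $P_z$. A trait centered at $z$ gives a rational point in the interior of $P_z$. Every such point arises in this way: subdivide so that it becomes a vertex, and take a trait centered in the corresponding stratum over $z$.

A \emph{logarithmic alteration} of $T$ is a logarithmic modification of the stack of $n$th roots of $\ov M$ (\cite[Section~4]{BV}), for some $n\ge1$. It is a toroidal stack, proper over $T$, with the same generic fiber.

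\subsection{Two lemmas}
Let $X$ be a $K$-variety. Call a map $X(\ov K)\to\QQ^m$ \emph{polyhedral} if $X$ has a finite partition into locally closed subsets, on each of which the map is a continuous rational piecewise affine function of the valuations of finitely many units. An example is $\min_i\val f_i$, for regular functions $f_i$ with no common zero. For another, let $Q$ be a projective $R$-scheme, $X\to Q_K$ a morphism, and $I\subseteq\cO_Q$ an ideal containing a power of $\pi$. A point of $X(\ov K)$ extends to a trait in $Q$, and the valuation of $I$ along this trait is polyhedral, as one sees from homogeneous generators of $I$.

\begin{lemma}\label{lem:tropical}
Let $(h_0,h)\colon X(\ov K)\to\QQ\times\QQ^m$ be polyhedral, and let $\psi$ be a rational polynomial of degree at most two. If $h_0^{-1}(0)$ is non-empty and $\psi\circ h$ is bounded above on it, then $\psi\circ h$ attains its supremum there.
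\end{lemma}

\begin{proof}
The tropicalization of an irreducible closed subvariety of a torus over $\ov K$ is a finite union of closed rational polyhedra, and the points lying over any of its rational points are Zariski dense (\cite[Theorems 3.2.3 and 3.3.5]{maclagan-sturmfels}). By Chevalley's theorem, $h(h_0^{-1}(0))$ is therefore the set of rational points of a finite union of closed rational polyhedra. A quadratic function that is bounded above on a polyhedron attains its maximum (\cite{frank-wolfe}). On the relative interior of a face containing a maximum point, the maximum points are defined by rational linear equations. So one of them is rational.
\end{proof}

\begin{lemma}\label{lem:proper}
Let $f\colon X\to Y$ be a separated morphism of algebraic spaces of finite type over $R$. Assume that $X_K$ is dense in $X$ and that $f_K$ is proper. If $f$ satisfies the existence part of the valuative criterion for traits, up to finite extension, then $f$ is proper.
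\end{lemma}

\begin{proof}
Embed $X$ as a dense open subspace of a proper $Y$-space $\ov X$ (\cite{CLO}). Then $\ov X_K=X_K$. A closed point of $\ov X\setminus X$ would be the center of a trait with generic point in $X$. That point extends to a trait in $X$, which contradicts the separatedness of $\ov X$ over $Y$.
\end{proof}

\section{Models and their reductions}\label{sec:models}

\subsection{Frames}
A \emph{model} of a vector bundle $E$ on $C_{K'}$ is an extension $\cE$ of $E$ to a vector bundle on the regular surface $C\sm_{R'}$. Equivalently, it is a choice of a lattice in $E$ at the generic point of each $C_v$. We write $\val_v$ for the valuation on $E$ defined by this lattice. The sheaf $j_*\cE$ is reflexive, and its formation commutes with extension of $R'$.

Consider a node joining $v$ and $w$, with complete local ring $A=R'[[x,y]]/(xy-t)$ and $\ell=\val t$. A \emph{frame} of $\cE$ at this node is a basis $(s_i)$ of $E$ over $A[1/\pi]$, together with elements $u_i\in K'^*$, such that $(s_i)$ is a basis of $\cE$ where $x\ne0$, and $(u_i^{-1}s_i)$ is a basis where $y\neq0$. With $a_i=\val u_i$ we then have
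\[
\val_v\Bigl(\sum c_is_i\Bigr)=\min_i\val_vc_i,\qquad
\val_w\Bigl(\sum c_is_i\Bigr)=\min_i(\val_wc_i+a_i).
\]
We may replace $(s_i,u_i)$ by $(xs_i,tu_i)$, which adds $\ell$ to $a_i$. If $p_i=u_i^{-1}$ is a divisor of $t$ in $R'$, the completion of $j_*\cE$ is $\bigoplus_i(x,p_i)s_i$.

\begin{lemma}
Frames exist.
\end{lemma}

\begin{proof}
This is the usual description of reflexive modules on an $A_{n-1}$-singularity. We may assume $t=\varpi^n$. Then $A$ is the degree zero part of the regular ring $B=R'[[\xi,\eta]]/(\xi\eta-\varpi)$, graded by $\ZZ/n$ with $\deg\xi=1$ and $\deg\eta=-1$. A reflexive $A$-module $N$ is the degree zero part of the reflexive hull of $N\otimes B$. This hull is free, with a homogeneous basis, so $N$ is a sum of modules $B_i$ with $0\le i<n$. Finally, $(\xi^i,\varpi^i)$ is a frame of $B_i$.
\end{proof}

\subsection{Reductions}
Let $\ov\cE_v$ be the fiber of $\cE$ at the generic point of $C_v$. Away from the nodes $\cE$ gives it order functions. At a node we put
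\[
\ord\Bigl(\sum\bar c_i\bar s_i\Bigr)=\min_i(\ord\bar c_i+a_i/\ell).
\]
An element $c=\sum_{n\in\ZZ}c_nx^n$ of $A[1/\pi]$ has $\val_vc=\min\val c_n$ and $\val_wc=\min(\val c_n+n\ell)$. It follows that, for $\bar s\ne0$,
\begin{equation}\label{eq:order}
\ell\ord\bar s=\max\{\val_ws\mid \val_vs=0\text{ and $s$ lifts }\bar s\},
\end{equation}
where $s$ runs over sections of $E$ over $A[1/\pi]$. So the order function does not depend on the frame. The weights are $a_i/\ell$ on the branch $C_v$, and $-a_i/\ell$ on the branch $C_w$.

\begin{definition}
The parabolic bundles $\ov\cE_v$ are the \emph{reductions} of $\cE$. The model $\cE$ is \emph{semistable} if all its reductions are semistable. Given $\lambda\in\QQ^V$, it is \emph{$\lambda$-semistable} if moreover $\mu(\ov\cE_v)=\lambda_v$ for all $v$.
\end{definition}

Reductions commute with tensor constructions, and are unchanged by extension of $R'$. A power of $\det\cE$ extends to a line bundle on $C_{R'}$, so
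\begin{equation}\label{eq:degree}
\sum_v\deg\ov\cE_v=\deg E.
\end{equation}
For $f\in(\epsilon\ZZ)^V$, the \emph{twist} $\cE(f)$ is the model with valuations $\val_v+f_v$. Twisting changes $a_i$ into $a_i+f_w-f_v$. Hence it preserves semistability, and
\begin{equation}\label{eq:twist}
\mu\bigl(\ov{\cE(f)}_v\bigr)=\mu(\ov\cE_v)+(\Delta f)_v.
\end{equation}
After extending $R'$, a semistable model can thus be twisted to become $\lambda$-semistable, for any $\lambda$ with sum $\mu(E)$. The vector $\lambda$ is only a normalization.

\subsection{Morphisms}
Let $\cE$ and $\cE'$ be models of $E$ and $E'$, and let $\phi\colon E\to E'$ be non-zero. Let $\rho_v$ be the largest number such that $\val_v\phi(s)\ge\val_vs+\rho_v$ for all $s$. Dividing $\phi$ by a scalar of valuation $\rho_v$ and reducing, we get a non-zero map $\phi_v\colon\ov\cE_v\to\ov{\cE'}_v$. It does not lower orders away from the nodes. At a node $e$ joining $v$ to $w$, formula \eqref{eq:order} gives
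\begin{equation}\label{eq:raise}
\ord\phi_v(\bar s)\ge\ord\bar s+(\rho_w-\rho_v)/\ell_e.
\end{equation}

\begin{proposition}\label{prop:generic}
A bundle that has a semistable model is semistable.
\end{proposition}

\begin{proof}
For a subbundle $G\subseteq E$, take the model $\cG=G\cap\cE$. The inclusion has $\rho=0$ and injective reductions. So $\mu(\ov\cG_v)\le\mu(\ov\cE_v)$ by \eqref{eq:raise}. Now sum over $v$ and use \eqref{eq:degree}.
\end{proof}

\begin{proposition}\label{prop:unique}
Let $\cE$ and $\cE'$ be $\lambda$-semistable models of bundles of coprime rank $r$ and degree $d$. Then every isomorphism $\phi$ between their generic fibers has a scalar multiple that extends to an isomorphism $\cE\simeq\cE'$.
\end{proposition}

\begin{proof}
Let $v$ be a vertex where $\rho_v$ is minimal. The coimage of $\phi_v$ has slope at least $\lambda_v$, and the image has slope at most $\lambda_v$. By \eqref{eq:raise} we get $\rho_w=\rho_v$ for all neighbors $w$ of $v$. So $\rho$ is constant, and after scaling $\phi$ it is zero. For every $v$ the same comparison now shows that the coimage and image have slope $\lambda_v$, and that the map between them preserves orders. Therefore $N_v=\ker\phi_v$ has degree $\lambda_v\rk N_v$, and $\gr^\alpha N_v=\ker\gr^\alpha\phi_v$ at each node.

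Fix a node joining $v$ and $w$, and $\alpha\in\QQ$. Choose frames of the two models in which every $a_i$ congruent to $\alpha\ell$ modulo $\ell$ is equal to $\alpha\ell$. The corresponding frame vectors give bases of $\gr^\alpha$ on $C_v$. Divided by a scalar of valuation $\alpha\ell$, they also give bases of $\gr^{-\alpha}$ on $C_w$. The entries of $\phi$ between these vectors are integral at both $v$ and $w$, so they lie in $A$. Their values at the node form the matrix of both $\gr^\alpha\phi_v$ and $\gr^{-\alpha}\phi_w$.

Thus $N_v$ and $N_w$ have opposite weights at the node, with equal multiplicities. It follows that all the $N_v$ have the same rank $h<r$, and that $\sum_v\deg N_v=hd/r$ is an integer. Hence $h=0$, and $\phi$ identifies the two lattices at every $v$.
\end{proof}

\section{Semistable reduction}\label{sec:reduction}

In this section $E$ is a bundle on $C_K$, and $\lambda\in\QQ^V$ has sum $\mu(E)$. We consider models of $E$ over all the rings $R'$ together.

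\subsection{A function on models}
Fix a reference model $\cE_0$. For another model $\cE$, choose a model $\cE_1$ contained in both, and set
\[
\chi(\cE)=\chi(j_*\cE/j_*\cE_1)-\chi(j_*\cE_0/j_*\cE_1),
\]
where Euler characteristics are computed with normalized lengths. In the same way, let $D_v(\cE)$ be the length of $\cE$ relative to $\cE_0$ at the generic point of $C_v$, multiplied by $\epsilon$. Let $\beta_{e,i}\in[0,1]$ represent the weights on either branch at $e$. We define
\begin{equation}\label{eq:psi}
\Psi(\cE)=\chi(\cE)+\sum_v(\kappa_v-\lambda_v)D_v(\cE)
+\frac12\sum_{e,i}\ell_e\beta_{e,i}(1-\beta_{e,i}).
\end{equation}
This number is invariant under extension of $R'$. For fixed $R'$ its values have bounded denominators.

For a subspace $F\subseteq\ov\cE_v$, let $\cE^F$ be the model whose lattice at $v$ is the preimage of $F$ in $\varpi^{-1}\cE$, and whose other lattices are those of $\cE$. Let $F^\flat$ be the vector bundle on $C_v$ formed by the sections of $F$ of non-negative order everywhere, and of positive order at the nodes.

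\begin{lemma}\label{lem:variation}
Set $h=\rk F$. Then $j_*\cE^F/j_*\cE\simeq F^\flat$, and
\[
\Psi(\cE^F)-\Psi(\cE)=\epsilon(\deg F-h\lambda_v)-\frac{\epsilon^2h}{2}\sum_{e\in C_v}\frac1{\ell_e}.
\]
\end{lemma}

\begin{proof}
At a node of $C_v$, take a frame with $\beta_i=a_i/\ell\in(0,1]$. Let $f_I$ be the Pl\"ucker coordinates of $F$, and choose $I$ minimizing $\ord f_I+\sum_{i\in I}\beta_i$. The completion of $F$ has a basis $\bar s_i+\sum_{m\notin I}\bar c_{mi}\bar s_m$, $i\in I$, and minimality gives $\ord\bar c_{mi}+\beta_m\ge\beta_i$. Lift each $\bar c_{mi}$ to an element $c_{mi}$ with $\val_wc_{mi}=\ell\ord\bar c_{mi}$. The corresponding unipotent change of basis is integral at both $v$ and $w$. So we may assume that $F$ is spanned by the $\bar s_i$ with $i\in I$.

A frame of $\cE^F$ is obtained by replacing these $s_i$ by $\varpi^{-1}s_i$. This replaces $a_i$ by $a_i-\epsilon\in[0,\ell)$. The section $\varpi^{-1}x^ns_i$ is integral at $w$ exactly when $n\ge0$. Hence the completion of $j_*\cE^F/j_*\cE$ is $\bigoplus_{i\in I}k[[x]]\bar s_i$, which proves the first assertion.

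Consequently $\chi$ increases by
\[
\epsilon\chi(F^\flat)=\epsilon\Bigl(\deg F-\sum_{e\in C_v}\sum_{i\in I_e}\beta_{e,i}+h(1-g(C_v))\Bigr),
\]
and $D_v$ increases by $\epsilon h$. In the last sum of \eqref{eq:psi}, each of the $hm_v$ terms with $i\in I_e$ increases by $\epsilon(\beta_{e,i}-\frac12)-\epsilon^2/(2\ell_e)$. Adding these contributions gives the formula.
\end{proof}

\begin{lemma}\label{lem:bounded-above}
If $E$ is semistable, then $\Psi$ is bounded above, uniformly in $R'$.
\end{lemma}

\begin{proof}
After a finite extension there is a non-zero bundle $G$ on $C_K$ with $H^0(E\otimes G)=H^1(E\otimes G)=0$ (\cite{faltings-stable}; see \cite{seshadri-curves} for any characteristic). Since $\mu(G)=g-1-\mu(E)$, by \eqref{eq:twist} we may choose, after a further extension, a model $\cG$ with $\mu(\ov\cG_v)=\kappa_v-\lambda_v$.

Let $\Psi'$ be the function \eqref{eq:psi} for $E\otimes G$, with $\kappa$ in place of $\lambda$. We have $\cE^F\otimes\cG=(\cE\otimes\cG)^{F\otimes\ov\cG_v}$. By Lemma~\ref{lem:variation}, the difference
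\[
\Psi'(\cE\otimes\cG)-\rk(G)\Psi(\cE)
\]
does not change when $\cE$ is replaced by $\cE^F$. Any two models can be enlarged to a common one by such steps, so the difference is constant. The middle term of $\Psi'$ vanishes, and the last one is bounded. The first is a constant minus the length of $H^1(j_*(\cE\otimes\cG))$, because $H^0$ is zero and $H^1$ has finite length.
\end{proof}

\subsection{Existence of a maximum}
Fix a very ample line bundle $\cO(1)$ on $C$.

\begin{lemma}\label{lem:regular}
There is an integer $n$, depending only on $C$, $\cO(1)$, $\lambda$ and the rank, with the following property. Suppose that
\begin{equation}\label{eq:near}
\mu(F)\le\lambda_v+m_v/2\quad\text{for all $v$ and all }0\ne F\subseteq\ov\cE_v.
\end{equation}
Then the special fiber of $(j_*\cE)(n)$ is globally generated and has no $H^1$.
\end{lemma}

\begin{proof}
By \eqref{eq:near} and \eqref{eq:degree}, the maximal slope of $\ov\cE_v^\flat$ is bounded above and its degree is bounded below. So its minimal slope is bounded below. By Lemma~\ref{lem:variation}, the sum $\bigoplus_v\ov\cE_v^\flat$ is a subsheaf of the special fiber of $j_*\cE$, with quotient supported at the nodes. This bounds the Castelnuovo--Mumford regularity of that fiber.
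\end{proof}

\begin{theorem}\label{thm:existence}
Every semistable bundle $E$ on $C_K$ has a $\lambda$-semistable model over some finite extension $R'$.
\end{theorem}

\begin{proof}
It is enough to show that $\Psi$ attains its supremum on the set of all models. Indeed, if $\cE$ is a maximum, then Lemma~\ref{lem:variation}, applied over extensions with $\epsilon\to0$, gives $\mu(F)\le\lambda_v$ for all $0\neq F\subseteq\ov\cE_v$. Equality holds for $F=\ov\cE_v$ by \eqref{eq:degree}.

Let $\mathcal B$ be the set of models satisfying the conclusion of Lemma~\ref{lem:regular}. For each $R'$, Lemma~\ref{lem:bounded-above} shows that $\Psi$ has a maximum among the models over $R'$. Since $\epsilon\le\ell_e$, this model satisfies \eqref{eq:near} by Lemma~\ref{lem:variation}, so it lies in $\mathcal B$. It therefore suffices to find a maximum of $\Psi$ on $\mathcal B$.

Extending $R$ once, we may assume that through each node $e$ there is a section $\sigma_e$ with $x=y=\sqrt{t_e}$. Choose also a section $\sigma_v$ of each $C^v$, and a basis of $H^0(E(n))$, of cardinality $N$. Let $Q$ be the Quot scheme of quotients of $\cO_C^N$ with the Hilbert polynomial of $E(n)$. Let $Z\subseteq Q$ be the open subscheme where the quotient has depth one, has no $H^1$, and has the $N$ given sections as a basis of $H^0$.

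Changing the basis of $H^0(E(n))$ gives a morphism $\GL_{N,K}\to Q_K$. Each $\gamma\in\GL_N(\ov K)$ thus determines a trait in $Q$. Let $h_0(\gamma)$ be the valuation along this trait of the ideal of $(Q\setminus Z)_k$. If $h_0(\gamma)=0$, the quotient sheaf is $(j_*\cE_\gamma)(n)$ for a model $\cE_\gamma\in\mathcal B$, and every model in $\mathcal B$ arises so. We express the terms of $\Psi(\cE_\gamma)$ through polyhedral functions of $\gamma$. Put $r=\rk E$.

The fiber of $\cE_\gamma(n)$ along $\sigma_v$ is generated by the values of the $N$ sections. So $D_v(\cE_\gamma)$ is a constant minus the smallest valuation of an $r\times r$ minor of the matrix of these values. The sections also form a basis of $H^0$, so
\[
\chi(\cE_\gamma)+n\sum_v\deg\bigl(\cO(1)|_{C_v}\bigr)D_v(\cE_\gamma)=\text{constant}-\val\det\gamma.
\]
Finally, if $pq=t_e$, the ideal $(x,p)$ has the presentation matrix
$\left(\begin{smallmatrix}x&-p\\-q&y\end{smallmatrix}\right)$.
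Its pullback along $\sigma_e$ is the sum of $R'$ and a cyclic module of length $\min(\val p,\val q)$. Hence the numbers $b_{e,i}=\ell_e\min(\beta_{e,i},1-\beta_{e,i})$, taken in order, are differences of valuations of Fitting ideals of the pullback of the universal quotient along $\sigma_e$. Only the Fitting ideals of index at least $r$ occur, and adding $t_e^r$ to them does not change these valuations. The last term of \eqref{eq:psi} equals $\sum b_{e,i}(\ell_e-b_{e,i})/(2\ell_e)$.

So on $h_0^{-1}(0)$ the function $\Psi$ is a quadratic polynomial in polyhedral functions. It is bounded above, and Lemma~\ref{lem:tropical} concludes the proof.
\end{proof}

\section{Logarithmic vector bundles}\label{sec:log}

\subsection{The moduli problem}
Let $T$ be a toroidal scheme.

\begin{definition}
A \emph{logarithmic vector bundle} over $T$ is a vector bundle $\cE$ on $C\sm_T$ that has a frame at $(e,z)$ for every node $e$ and every $z\in T(k)$. By this we mean that, on an \'etale neighborhood of $(e,z)$ in $C_T$, there are a basis $(s_i)$ of $\cE$ where $x\ne0$, and elements $u_i\in M\gp_{T,z}$, such that $(u_i^{-1}s_i)$ is a basis where $y\ne0$.

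We call $\cE$ \emph{semistable} if its fibers over $T_K$ are semistable and its pullback to every trait is a semistable model. We define \emph{$\lambda$-semistable} in the same way.
\end{definition}

The classes of the $u_i$ in $\ov M\gp_z/\ZZ t_e$ are unique up to order. Indeed, take two frames. At each rational interior point of $P_z$ the two lists of values agree up to a permutation and multiples of $\ell_e$, because they give the weights on a trait. Only finitely many permutations and multiples can occur, so one choice works identically on $P_z$.

A section of $\ov M\gp$ determines a line bundle on $T$, trivialized on $T_K$. Thus for $f\in\Gamma(T,\ov M\gp)^V$ we can form the twist $\cE(f)$, which equals $f_v^{-1}\cE$ on $C^v_T$. It is again a logarithmic vector bundle.

\begin{definition}
Consider the category fibered in groupoids over toroidal schemes whose objects are the semistable logarithmic vector bundles of rank $r$ and degree $d$. An arrow over $T$ is an isomorphism on $C_{T_K}$, taken up to $\cO(T_K)^*$, such that for each $v$ some multiple of it by an element of $\cO(T_K)^*$ extends to an isomorphism on $C^v_T$. We denote by $\LogU(r,d)$ the associated stack for the \'etale topology.
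\end{definition}

In other words, we identify a bundle with its twists and remove the scalar automorphisms. By smooth descent $\LogU(r,d)$ can also be evaluated on toroidal stacks.

\subsection{Adapted bundles}
From now on we fix $r$, $d$, a vector $\lambda\in\QQ^V$ with sum $d/r$, and a common denominator $D$ of the $\lambda_v$. A logarithmic vector bundle of rank $r$ and degree $d$ is \emph{adapted} if, for every $z\in T(k)$, none of the functions
\begin{equation}\label{eq:walls}
\nu\longmapsto c+\sum_{e,i}n_{e,i}\frac{\nu(u_{e,i})}{\ell_e},\qquad
c\in\tfrac1D\ZZ,\quad n_{e,i}\in\{0,\pm1,\pm2\},
\end{equation}
takes both signs on $P_z$.

This set of functions does not depend on the frames. Only finitely many of them change sign, and frames at $z$ serve at all nearby points. So for any logarithmic vector bundle their zero sets define a subdivision, and hence a logarithmic modification of $T$. A morphism from a toroidal scheme to $T$ lifts to this modification exactly when the pullback of the bundle is adapted. The construction commutes with smooth base change, so it applies to toroidal stacks.

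\begin{proposition}\label{prop:open}
Let $\cE$ be adapted. There is an open subscheme $T^\lambda\subseteq T$ whose generic fiber is the semistable locus in $T_K$, and which contains a trait exactly when the corresponding model is $\lambda$-semistable.
\end{proposition}

\begin{proof}
We work \'etale locally around $z\in T(k)$, with fixed frames. They extend the restriction of $\cE$ to a vector bundle on $C_v\times T_k$, with bases near the nodes. For a rational point $\nu\in P_z$, give the basis vectors the orders $\pm\nu(u_{e,i})/\ell_e$, the sign depending on the branch. We get a family $W_v(z',\nu)$ of parabolic bundles with fixed weights, parametrized by $z'\in T_k$. For $z'$ near $z$, the polytope $P_{z'}$ is a face of $P_z$. A trait with center $z'$ and associated point $\nu$ has reductions $W_v(z',\nu)$.

By \eqref{eq:degree}, $\lambda$-semistability means that $\deg F-\lambda_v\rk F\le0$ for all $v$ and $F$. The order of a generator of $\det F$ at $e$ is
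\[
\min_I\Bigl(\ord f_I\pm\sum_{i\in I}\nu(u_{e,i})/\ell_e\Bigr),
\]
where the $f_I$ are its Pl\"ucker coordinates. So, as a function of $\nu$, the quantity $\deg F-\lambda_v\rk F$ is the minimum of finitely many functions \eqref{eq:walls}. As $\cE$ is adapted, if this minimum is non-positive at one interior point of $P_z$, then it is non-positive on all of $P_z$. In particular the $\lambda$-semistability of a trait depends only on its center. Call a center \emph{good} when it holds.

Suppose that $z$ is good, and choose a rational point $\nu$ in the relative interior of each face of $P_z$. The finitely many bundles $W_v(z,\nu)$ are semistable of slope $\lambda_v$. The same is then true of $W_v(z',\nu)$ for $z'$ near $z$. So the good points are the closed points of an open subset of $T_k$. By Proposition~\ref{prop:generic}, no good point lies in the closure of the non-semistable locus of $T_K$. This proves the proposition.
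\end{proof}

\subsection{A parameter stack}
Let $\fT$ be the algebraic stack of flat families of sheaves on the fibers of $C$ that have depth one, rank $r$ on every component, and Euler characteristic $d+r(1-g)$. It is locally of finite type over $R$, with affine diagonal.

We recall its local structure (\cite[Sections 3 and 4]{faltings-moduli}). Let $Z_e$ be the $R$-scheme of pairs of square matrices of size $m$ with $PQ=QP=t_e$, where $m$ is the number of non-free summands at $e$ of a given sheaf on $C_k$. A versal deformation ring of this sheaf is formally smooth over the complete local ring of $\prod_eZ_e$ at the origin. At $e$ the versal sheaf is the sum of a free module and the cokernel of
$\left(\begin{smallmatrix}x&-P\\-Q&y\end{smallmatrix}\right)$.

\begin{proposition}\label{prop:stack}
There is a proper representable morphism $\fG\to\fT$, an isomorphism over $K$, with $\fG$ log smooth over $R$, and with the following property. For toroidal $T$, restriction to $C\sm_T$ is an equivalence from $\fG(T)$ to the groupoid of adapted logarithmic vector bundles and their isomorphisms as vector bundles.
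\end{proposition}

\begin{proof}
Restrict the universal sheaf to the subscheme $\{x=y=0\}\simeq\spec R/(t_e)$ of $C$, and view the result as a coherent sheaf $N_e$ on $\fT$. In the local model, $N_e$ is the cokernel of the block diagonal matrix $P\oplus Q\oplus t_eI_{r-m}$. Let $\fG_0$ be the normalized blow-up of $\fT$ along the product of all the Fitting ideals of all the $N_e$. It is flat over $R$, because $(t_e^r)$ is one of these ideals.

To prove that $\fG_0$ is log smooth we may work on $\prod Z_e$, by excellence and Artin approximation. Suppose that the determinantal ideals of a block diagonal matrix over a local ring are invertible. Then one entry divides all the others, and it can be split off by row and column operations within its block. By induction, each block can be diagonalized, with entries totally ordered by divisibility. So on our blow-up the determinantal ideals of $P$ are invertible.

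Let $Y_e\to Z_e$ be universal among $R$-flat schemes on which the determinantal ideals of $P$ are invertible. It is covered by the open sets where, after permuting rows and columns, these ideals are generated by the leading principal minors. On such a set we can write uniquely
\[
P=L\operatorname{diag}(p_1,\dots,p_m)\,U,\qquad p_i=z_1\cdots z_i,
\]
with $L$ lower and $U$ upper unitriangular. The matrix $Q=t_eP^{-1}$ is regular exactly when $p_m$ divides $t_e$. So the open set is the product of an affine space and $\{z_1\cdots z_{m+1}=t_e\}$, which is log smooth over $R$. On $\prod Y_e$ the Fitting ideals are monomial, so their normalized blow-up is a logarithmic blow-up. Hence $\fG_0$ is log smooth.

This also shows that over $\fG_0$ the universal sheaf at a node is formally isomorphic to $\bigoplus(x,p_i)$, where the $p_i$ are sections of $M$ dividing $t_e$. Two finite modules over a noetherian local ring with isomorphic completions are isomorphic. So the universal sheaf restricts to a logarithmic vector bundle, with $u_i=p_i^{-1}$. Let $\fG\to\fG_0$ be the logarithmic modification that makes it adapted.

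Let $T$ be toroidal. The functor $\fG(T)\to\fT(T)$ is fully faithful, because $\fG\to\fT$ is separated, representable and an isomorphism over $K$. A sheaf $\cF\in\fT(T)$ has depth at least two along the nodes, so $\cF=j_*j^*\cF$. Thus restriction is fully faithful.

Conversely, let $\cE$ be adapted. By \eqref{eq:walls} we can multiply the $u_i$ by powers of $t_e$ so that $p_i=u_i^{-1}$ divides $t_e$. Again by \eqref{eq:walls}, the $p_i$ and the $t_e/p_i$ are then totally ordered by divisibility. So $j_*\cE$, which is locally $\bigoplus(x,p_i)$, is an object of $\fT(T)$ for which all the Fitting ideals above are invertible. Since $T$ is normal and flat, it lifts to $\fG_0$; since $\cE$ is adapted, it lifts to $\fG$.
\end{proof}

\section{The main theorem}\label{sec:main}

By Propositions \ref{prop:open} and \ref{prop:stack}, the $\lambda$-semistable locus is an open substack $\fG^\lambda\subseteq\fG$. Let $\cM_\lambda$ be its rigidification (\cite{ACV}) along the scalar automorphisms $\gm$. Its generic fiber is the rigidified stack of semistable bundles on $C_K$. When $r$ and $d$ are coprime, this is the projective variety $U(r,d)$.

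\begin{theorem}\label{thm:main}
The stack $\cM_\lambda$ is of finite type and log smooth over $R$, and the following hold.
\begin{enumerate}[\upshape (a)]
\item The morphism $\cM_\lambda\to\LogU(r,d)$ is fully faithful. If $T$ is a toroidal stack of finite type, every object of $\LogU(r,d)(T)$ comes from $\cM_\lambda$ after a logarithmic alteration of $T$.
\item Every point of $\cM_\lambda(\ov K)$ extends to a trait in $\cM_\lambda$.
\item If $r$ and $d$ are coprime, $\cM_\lambda$ is proper over $R$, with finite diagonal.
\item If $k$ has characteristic zero, tensor product defines morphisms
\[
\LogU(r,d)\times\LogU(r',d')\longrightarrow\LogU(rr',rd'+r'd).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Log smoothness follows from Proposition~\ref{prop:stack}. Every $k$-point of $\fG^\lambda$ is the center of a $\lambda$-semistable trait, to which Lemma~\ref{lem:regular} applies. Semistable bundles on the generic fiber are bounded as well. So $\fG^\lambda$ lies over a quasi-compact open substack of $\fT$, and $\cM_\lambda$ is of finite type.

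(a) Let $\cE$ and $\cE'$ be $\lambda$-semistable over $T$. An arrow between them in $\LogU(r,d)$ is given locally by an isomorphism $\cE\simeq\cE'(f)$. By \eqref{eq:twist} we have $\Delta f=0$ on every trait. So all the $f_v$ are equal in $\ov M\gp$, and locally the arrow comes from an isomorphism $\cE\simeq\cE'$, unique up to $\gm$. With Proposition~\ref{prop:stack}, this gives full faithfulness.

Now let $\cE$ be any semistable logarithmic vector bundle over a toroidal scheme $T$. There is a unique section $\delta_v$ of $\ov M\gp\otimes\QQ$ whose value on each trait is $\lambda_v-\mu(\ov\cE_v)$. Indeed, the description of the reductions in the proof of Proposition~\ref{prop:open} gives it locally, as a rational combination of $\pi$ and the $u_{e,i}$, and a section is determined by its values on traits. Since $\sum\delta_v=0$, we can solve $\Delta f=\delta$ with $f_v\in\Gamma(T,\frac1n\ov M\gp)$ for some $n$. On the stack of $n$th roots the twist $\cE(f)$ is defined, and it is $\lambda$-semistable. After the modification that makes it adapted, it defines a morphism to $\cM_\lambda$.

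For a general object, do this on a finite smooth cover of $T$, with a single $n$. On overlaps the twisted bundles are locally isomorphic, by the first paragraph. So the modifications glue, and the morphisms glue by full faithfulness.

(b) Over a trait every model is adapted, because $P_z$ is a point. So this is Theorem~\ref{thm:existence}.

(c) Let $T\to\fG^\lambda$ be a smooth cover by a scheme of finite type, and put $I=T\times_{\cM_\lambda}T$. The stack $\fG^\lambda$ has affine diagonal, and the scalars are closed in its inertia. Hence $I\to T\times_RT$ is separated, with affine fibers. It is a closed immersion over $K$, and $I_K$ is dense in $I$ because $I$ is smooth over $T$. Proposition~\ref{prop:unique} gives the valuative criterion for traits. By Lemma~\ref{lem:proper} the morphism is proper, hence finite. Thus $\cM_\lambda$ has finite diagonal.

By \cite[Theorem~2.7]{EHKV} there is a finite surjection $X\to\cM_\lambda$ from a scheme, which is then separated over $R$. We may replace $X$ by the closure of $X_K$. The generic fiber $X_K$ is finite over $U(r,d)$, so it is proper. By (b) and finiteness, every $\ov K$-point of $X$ extends to a trait. Lemma~\ref{lem:proper} shows that $X$ is proper, and therefore so is $\cM_\lambda$.

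(d) The tensor product of two frames is a frame, so a tensor product of logarithmic vector bundles is a logarithmic vector bundle. The operation is compatible with twists. On a trait, the reductions of the product are the products of the reductions. In characteristic zero these are semistable, and so are the products of the fibers over $T_K$.
\end{proof}

\begin{corollary}
For any two choices $\lambda$ and $\lambda'$, the identity of the generic fiber extends to a morphism from a logarithmic alteration of $\cM_\lambda$ to $\cM_{\lambda'}$. If $k$ has characteristic zero, let $\cM$, $\cM'$ and $\cM''$ be any of these stacks for $(r,d)$, $(r',d')$ and $(rr',rd'+r'd)$. Then tensor product extends to a morphism to $\cM''$ from a logarithmic alteration of the fine and saturated product $\cM\times_R\cM'$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main}(a) to the universal object, and to the tensor product of the two universal objects.
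\end{proof}

\begin{example}\label{ex:rank-one}
Let $r=1$, and let $T$ be a regular toroidal scheme that is log smooth over $R$. A line bundle on $C_{T_K}$ extends to the regular scheme $C\sm_T$. The strictly local ring $A$ of $C_T$ at a node is log regular. Its class group is therefore generated by boundary divisors, and $\Pic A[1/\pi]=0$. The divisor of a generator of our bundle over $A[1/\pi]$ is vertical. On each of the two open sets $x\neq0$ and $y\ne0$ it is the divisor of an element of $M\gp_{T,z}$, because $T$ is regular. Rescaling the generator gives a frame.

So every extension is a logarithmic line bundle, and it is automatically semistable. Two extensions differ by a twist. As $C$ has a section, and line bundles on $T_K$ are trivial locally on $T$, we obtain
\[
\LogU(1,d)(T)=\Pic^d_{C_K/K}(T_K).
\]
By the N\'eron mapping property for log smooth morphisms (\cite{HMOP}), restriction to $T_K$ identifies $\LogPic^0(T)$ with $\Pic^0_{C_K/K}(T_K)$. Translating by a section of $C$, we conclude that $\LogU(1,d)(T)=\LogPic^d(T)$, compatibly with tensor products.
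\end{example}

\begin{thebibliography}{DHKMS}

\bibitem[ACV03]{ACV} D.~Abramovich, A.~Corti and A.~Vistoli, \emph{Twisted bundles and admissible covers}, Comm. Algebra \textbf{31} (2003).

\bibitem[BCW26]{BCW} L.~Battistella, F.~Carocci and J.~Wise, \emph{Vector bundles on Olsson fans}, arXiv:2602.05685.

\bibitem[BV12]{BV} N.~Borne and A.~Vistoli, \emph{Parabolic sheaves on logarithmic schemes}, Adv. Math. \textbf{231} (2012).

\bibitem[Bur92]{burnol} J.-F.~Burnol, \emph{Remarques sur la stabilit\'e en arithm\'etique}, Internat. Math. Res. Notices (1992).

\bibitem[CLO12]{CLO} B.~Conrad, M.~Lieblich and M.~Olsson, \emph{Nagata compactification for algebraic spaces}, J. Inst. Math. Jussieu \textbf{11} (2012).

\bibitem[DW93]{daskalopoulos-wentworth} G.~Daskalopoulos and R.~Wentworth, \emph{Local degeneration of the moduli space of vector bundles and factorization of rank two theta functions.~I}, Math. Ann. \textbf{297} (1993).

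\bibitem[DHKMS]{DHKMS} H.~Dell, X.~Hu, P.~Kennedy-Hunt, K.~Manali Rahul and M.~Schimpf, \emph{Coherent sheaves in logarithmic geometry}, arXiv:2604.05053.

\bibitem[DW05]{deninger-werner} C.~Deninger and A.~Werner, \emph{Vector bundles on $p$-adic curves and parallel transport}, Ann. Sci. \'Ecole Norm. Sup. \textbf{38} (2005).

\bibitem[Don85]{donaldson} S.~K.~Donaldson, \emph{Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. \textbf{50} (1985).

\bibitem[EHKV01]{EHKV} D.~Edidin, B.~Hassett, A.~Kresch and A.~Vistoli, \emph{Brauer groups and quotient stacks}, Amer. J. Math. \textbf{123} (2001).

\bibitem[Fal93]{faltings-stable} G.~Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. \textbf{2} (1993).

\bibitem[Fal96]{faltings-moduli} G.~Faltings, \emph{Moduli-stacks for bundles on semistable curves}, Math. Ann. \textbf{304} (1996).

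\bibitem[FW56]{frank-wolfe} M.~Frank and P.~Wolfe, \emph{An algorithm for quadratic programming}, Naval Res. Logist. Quart. \textbf{3} (1956).

\bibitem[Gie84]{gieseker} D.~Gieseker, \emph{A degeneration of the moduli space of stable bundles}, J. Differential Geom. \textbf{19} (1984).

\bibitem[HMOP23]{HMOP} D.~Holmes, S.~Molcho, G.~Orecchia and T.~Poiret, \emph{Models of Jacobians of curves}, J. Reine Angew. Math. \textbf{801} (2023).

\bibitem[Kaj93]{kajiwara} T.~Kajiwara, \emph{Logarithmic compactifications of the generalized Jacobian variety}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{40} (1993).

\bibitem[Kat94]{kato} K.~Kato, \emph{Toric singularities}, Amer. J. Math. \textbf{116} (1994).

\bibitem[Kau05]{kausz} I.~Kausz, \emph{A Gieseker type degeneration of moduli stacks of vector bundles on curves}, Trans. Amer. Math. Soc. \textbf{357} (2005).

\bibitem[Lan75]{langton} S.~G.~Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. \textbf{101} (1975).

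\bibitem[MS15]{maclagan-sturmfels} D.~Maclagan and B.~Sturmfels, \emph{Introduction to tropical geometry}, Graduate Studies in Mathematics 161, Amer. Math. Soc., 2015.

\bibitem[MS80]{MS} V.~B.~Mehta and C.~S.~Seshadri, \emph{Moduli of vector bundles on curves with parabolic structures}, Math. Ann. \textbf{248} (1980).

\bibitem[MW22]{MW} S.~Molcho and J.~Wise, \emph{The logarithmic Picard group and its tropicalization}, Compos. Math. \textbf{158} (2022).

\bibitem[NS99]{NS} D.~S.~Nagaraj and C.~S.~Seshadri, \emph{Degenerations of the moduli spaces of vector bundles on curves.~II}, Proc. Indian Acad. Sci. Math. Sci. \textbf{109} (1999).

\bibitem[Ols04]{olsson} M.~Olsson, \emph{Semistable degenerations and period spaces for polarized K3 surfaces}, Duke Math. J. \textbf{125} (2004).

\bibitem[Pan96]{pandharipande} R.~Pandharipande, \emph{A compactification over $\ov M_g$ of the universal moduli space of slope-semistable vector bundles}, J. Amer. Math. Soc. \textbf{9} (1996).

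\bibitem[Sch04]{schmitt} A.~Schmitt, \emph{The Hilbert compactification of the universal moduli space of semistable vector bundles over smooth curves}, J. Differential Geom. \textbf{66} (2004).

\bibitem[Ses82]{seshadri} C.~S.~Seshadri, \emph{Fibr\'es vectoriels sur les courbes alg\'ebriques}, Ast\'erisque \textbf{96} (1982).

\bibitem[Ses93]{seshadri-curves} C.~S.~Seshadri, \emph{Vector bundles on curves}, Contemp. Math. \textbf{153} (1993).

\bibitem[Sol13]{solis} P.~Solis, \emph{A complete degeneration of the moduli of $G$-bundles on a curve}, preprint, 2013.

\end{thebibliography}

\end{document}
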